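# The asymptotic closing lemma and Zeeman's tolerance stability conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any point of a closed manifold can be placed in the stable manifold of a hyperbolic periodic orbit by a $C^1$-small perturbation of a given diffeomorphism. Hence the stable manifolds of the periodic orbits of a $C^1$-generic diffeomorphism are dense. We use this to decide Zeeman's tolerance stability conjecture in $\mathrm{Diff}^1(M)$ for every closed manifold $M$: it holds if and only if $\dim M\le2$. The same answer holds for the genericity of orbital shadowing. In dimension at least three, the conjecture fails in every $C^r$ topology, $r\ge1$.

## 1. Introduction

Throughout, $M$ is a closed connected manifold, and "generic" means "in a residual set".

### Asymptotic closing

Pugh's closing lemma [P] makes a recurrent point periodic by a $C^1$-small perturbation. The *asymptotic closing problem* asks whether an arbitrary point $x$ can be made asymptotically periodic.

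The connecting lemmas of Hayashi [H] and Bonatti–Crovisier [BC] address the case where a periodic orbit can already be reached from $x$ by pseudo-orbits; see the survey [C2]. Crovisier [C1, Proposition 10] and Wang [W, Propositions 2 and 3] make an orbit converge to an existing invariant set. These results leave open the case where $x$ reaches only aperiodic classes, and such classes exist locally generically [BD]. The difficulty is that a perturbation creating a periodic orbit near $\omega(x)$ also diverts the orbit of $x$.

**Theorem A (asymptotic closing lemma).** *Let $f\in\mathrm{Diff}^1(M)$ and $x\in M$. Every $C^1$-neighbourhood of $f$ contains a diffeomorphism $g$ for which $x$ lies in the stable manifold of a hyperbolic periodic orbit $O$.*

*Moreover, let $\varepsilon>0$, and let $\Lambda\subset\omega(x)$ be any minimal set other than a non-hyperbolic periodic orbit. Then one can require, in the Hausdorff distance, that $O$ be $\varepsilon$-close to $\Lambda$ and that the closures of the forward orbits of $x$ under $f$ and $g$ be $\varepsilon$-close.*

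**Corollary B.** *For generic $f\in\mathrm{Diff}^1(M)$, the union of the stable manifolds of the hyperbolic periodic orbits is dense in $M$. So is the union of their unstable manifolds.*

Corollary B was known when the quasi-attractors are homoclinic classes. This includes tame systems [BC] and systems far from homoclinic tangencies ([Y]; see also [CP]). Conservative versions appear in [BC] and, for $C^r$ surface maps, in [KLN]. To my knowledge the general case was open.

### Orbital shadowing and tolerance stability

Let $\mathcal K(M)$ be the space of nonempty compact subsets of $M$, with the Hausdorff distance. Define two compact subsets of it:

- $\mathrm{Orb}(f)$ is the closure of the set of closures of full $f$-orbits.
- $\mathrm{pOrb}(f)$ is the set of limits of closures of bi-infinite $\delta_n$-pseudo-orbits, with $\delta_n\to0$.

The map $f$ has the *orbital shadowing property* (OSP) of [PRS] exactly when $\mathrm{pOrb}(f)=\mathrm{Orb}(f)$. It is *tolerance stable* in $\mathrm{Diff}^r(M)$ if $g\mapsto\mathrm{Orb}(g)$ is continuous at $f$.

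Zeeman's conjecture, published by Takens in 1971 [T], says that tolerance stability is generic. White [Wh] gave a counterexample within a special space of maps; for the $C^0$ topology see [M]. In $\mathrm{Diff}^1(M)$, the best previous results are these:

- Pointwise shadowing is not dense in general (Bonatti–Díaz–Turcat [BDT]).
- Generically, pseudo-orbits are Hausdorff-close to *finite* orbit segments. From this Crovisier obtained a criterion for the conjecture [C1].
- OSP is not dense when $M=S^2\times S^1$ (Osipov [O]).

Call an orbit in $W^u(P)\cap W^s(Q)$, with $P,Q$ hyperbolic periodic orbits, a *deficient connection* if $\dim W^u(P)+\dim W^s(Q)<\dim M$.

**Theorem C.** *For generic $f\in\mathrm{Diff}^1(M)$:*

1. *$f$ is tolerance stable if and only if it has OSP.*
2. *Both properties hold unless $f$ is a $C^1$-limit of diffeomorphisms with a deficient connection.*

**Theorem D.** *If $\dim M\ge3$, there is a nonempty open set $\mathcal V\subset\mathrm{Diff}^1(M)$ such that, for every $1\le r\le\infty$, no element of $\mathcal V\cap\mathrm{Diff}^r(M)$ is tolerance stable in $\mathrm{Diff}^r(M)$. No Kupka–Smale element of $\mathcal V$ has OSP.*

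Deficient connections do not exist in dimension at most two, so we obtain a complete answer.

**Corollary E.** *Tolerance stability is generic in $\mathrm{Diff}^1(M)$ if and only if $\dim M\le2$. The same is true of OSP.*

The surface case does not assume Smale's conjecture on the density of hyperbolicity. We do not settle the case of surfaces with $r\ge2$. Theorem D is elementary and uses Osipov's idea of isolating both ends of a connection. The main work is Theorem A.

**Idea of the proof of Theorem A.** We reduce to the case where $\omega(x)$ is minimal and partially hyperbolic, with no domination inside its centre bundle. At a closest return of the orbit we start Pugh's closing process, but stop it just before the two strands meet. They are then much closer to each other than to any third strand. We move both together, which closes one into a periodic orbit and leaves the other beside it. Finally, the absence of domination lets us steer their difference into a contracting direction.

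## 2. Tools

We write $\mathrm{Nb}_\varepsilon(X)$ for the open $\varepsilon$-neighbourhood of $X$, and $m(A)=\|A^{-1}\|^{-1}$. Note that $m(AA')\ge m(A)m(A')$. We use the Kupka–Smale theorem, standard facts on hyperbolic sets and dominated splittings [BDV], adapted metrics [G], and the following four statements.

**(T1) Connecting lemma** ([H, WX]; for this form see [BC, C1]). Given $f$ and $\eta>0$, there is $N$ with the following property. Every point $z$ that is not periodic of period $\le N$ has arbitrarily small open neighbourhoods $V\subset U$, with *tower* $T=\bigcup_{k=0}^Nf^k(U)$, such that the following holds.

Let $h$ be a diffeomorphism equal to $f$ on $T$. Let $\Gamma$ be an $h$-orbit segment from $p\notin T$ to $V$, and $\Gamma'$ one from $V$ to $q\notin T$. Then some diffeomorphism, $\eta$-close to $h$ in $C^1$ and equal to $h$ outside $T$, has an orbit segment of positive length from $p$ to $q$ contained in $\Gamma\cup\Gamma'\cup T$.

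**(T2) Liao's selecting lemma** (see [We]). Say that a compact invariant set $\Lambda$ has *property* (H) if there are hyperbolic periodic points $q_n$, converging to a point of $\Lambda$, such that for every $\varepsilon>0$ and all large $n,n'$, the orbit of $q_n$ lies in $\mathrm{Nb}_\varepsilon(\Lambda)$ and $W^u_\varepsilon(q_{n'})\cap W^s_\varepsilon(q_n)\ne\emptyset$.

Suppose that a diffeomorphism $F$ has an invariant splitting $E\oplus E'$ over $\Lambda$ into nonzero bundles, with $\|DF|E\|\le\lambda_0\,m(DF|E')$ pointwise. Let $\lambda_0<\lambda_1<1$, and put $\pi_n(y)=\prod_{k<n}\|DF|E(F^ky)\|$. Assume that:

- some $b\in\Lambda$ has $\pi_n(b)\ge1$ for all $n\geq 1$;
- the $\omega$-limit set of every point of $\Lambda$ contains a point $c$ with $\pi_n(c)\le\lambda_1^n$ for all $n\geq 1$.

The selecting lemma then gives hyperbolic periodic orbits of stable dimension $\dim E$ arbitrarily near $\Lambda$, each containing a point with stable and unstable manifolds of uniform size. In particular, (H) holds.

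**(T3) Crovisier's theorem** [C1]. For generic $f$, each $K\in\mathrm{pOrb}(f)$ is a Hausdorff limit of finite $f$-orbit segments.

**(T4) Local perturbations.** Given a continuous Riemannian metric and a neighbourhood $\mathcal U$ of $f$, the following holds for all small $\rho>0$. Let $B(b_k,\sigma_k/3)$ be finitely many disjoint balls of sufficiently small radii. Let $G_k$ be $C^1$ maps on them with
$$d(G_k(b_k),f(b_k))\le\rho\sigma_k,\qquad \|DG_k-Df\|\le2\rho .$$
Then some $g\in\mathcal U$ equals $G_k$ on each $B(b_k,\sigma_k/6)$ and equals $f$ outside the larger balls. This follows by interpolation with a bump function.

Here and below, charts are exponential charts of an auxiliary smooth metric, and nearby tangent spaces are compared in these charts.

## 3. Reduction to a partially hyperbolic minimal set

Let $K$ be compact and let $\Lambda\subset K$ be a minimal set. Write $x\rightsquigarrow_K\Lambda$ if there are orbit segments $\gamma_n\subset\mathrm{Nb}_{1/n}(K)$ whose initial points tend to $x$ and whose terminal points tend to $\Lambda$. We prove a stronger form of Theorem A.

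**Theorem A′.** *Suppose that $x\rightsquigarrow_K\Lambda$, and that $\Lambda$ is infinite or is a hyperbolic periodic orbit. For every neighbourhood $\mathcal U$ of $f$ and every $\varepsilon>0$, there is $g\in\mathcal U$ such that the forward $g$-orbit of $x$ stays in $\mathrm{Nb}_\varepsilon(K)$ and converges to a hyperbolic periodic orbit in $\mathrm{Nb}_\varepsilon(\Lambda)$.*

For the second part of Theorem A, let $K$ be the closure of the forward orbit of $x$. The reverse Hausdorff inclusions follow by taking $\mathcal U$ and $\varepsilon$ smaller. Indeed, a finite initial piece of the orbit is nearly dense in $K$, and every long orbit segment in $\Lambda$ is nearly dense in $\Lambda$. For the first part of Theorem A, first approximate $f$ by a Kupka–Smale diffeomorphism.

**Lemma 1.** *An infinite minimal set $\Lambda$ has property* (H) *or the following property.*

(P) *There is a dominated splitting $T_\Lambda M=E^s\oplus E^c\oplus E^u$. The bundles $E^s$ and $E^u$, possibly zero, are uniformly contracted and expanded respectively. The bundle $E^c\neq0$ has no dominated splitting, and every ergodic measure on $\Lambda$ has a nonpositive Lyapunov exponent in $E^c$.*

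*Proof.* Assume that (H) fails. Let $E\oplus E'$ be a dominated splitting with $E\ne0$, allowing $E'=0$. We claim that if some ergodic measure $\mu$ has only negative exponents in $E$, then $E'\ne0$ and $E$ is uniformly contracted.

Take a large iterate $F$ of $f$, so that $\int\log\|DF|E\|\,d\mu<0$ and domination holds in one step. By the ergodic theorem and Pliss's lemma, some point $c$ has $\pi_n(c)\le\lambda_1^n$ for all $n$, with $\lambda_1<1$ close to $1$. The set $\Lambda$ is a finite union of $F$-minimal sets permuted cyclically by $f$. Let $\Lambda'$ be the one containing $c$.

If $E'=0$, the iterates of $F$ contract a ball around the recurrent point $c$, so $c$ is periodic. This is impossible. Hence $E'\ne0$, and by (T2) every $b\in\Lambda'$ has $\pi_n(b)<1$ for some $n$. By compactness $E$ is uniformly contracted on $\Lambda'$, hence on $\Lambda$. This proves the claim. It also holds for $f^{-1}$, since (H) is symmetric in time.

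Let $E_1\oplus\dots\oplus E_\ell$ be the finest dominated splitting. Let $E^s=E_1\oplus\dots\oplus E_k$ be the largest uniformly contracted initial sum. By the claim, $k<\ell$. Put $E^c=E_{k+1}$, and let $E^u$ be the sum of the remaining bundles.

By the claim and the maximality of $k$, every ergodic measure has a nonnegative exponent in $E^c$. By domination it has only positive exponents in $E^u$, so $E^u$ is uniformly expanded. If some ergodic measure had only positive exponents in $E^c$, the claim for $f^{-1}$ would make $\Lambda$ hyperbolic. The Anosov closing lemma would then give (H). ∎

The next lemma is a variant of the asymptotic connecting results of [C1, W].

**Lemma 2.** *Suppose that $\Lambda$ is infinite, $x\notin\Lambda$ and $x\rightsquigarrow_K\Lambda$. There are $g$ arbitrarily close to $f$, equal to $f$ on $\Lambda$, and $x'\notin\Lambda$ arbitrarily close to $x$, such that the forward $g$-orbit of $x'$ stays in $\mathrm{Nb}_\varepsilon(K)$ and $\omega_g(x')=\Lambda$.*

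*Proof.* Let $W\not\ni x$ be a closed neighbourhood of $\Lambda$, and consider the maximal terminal piece of $\gamma_n$ contained in $W$. Its length tends to infinity. Along a subsequence, its initial point converges to a point $y$, which we call an *entry point* of $W$. The forward orbit of $y$ lies in $W$. Also $y\notin\Lambda$, because $f^{-1}(y)\notin\operatorname{int}W$.

Fix a small neighbourhood $V_0$ of $x$, and numbers $\eta_s>0$ with small sum. Let $N_s$ correspond to $\eta_s$ in (T1). Passing to successive subsequences, choose inductively:

- numbers $\varepsilon_s\downarrow0$, less than $\varepsilon/4$, such that $\mathrm{Nb}_{2\varepsilon_s}(\Lambda)$ misses $V_0,T_1,\dots,T_{s-1}$ and all periodic points of period $\le N_s$;
- an entry point $y_s$ of $W_s=\overline{\mathrm{Nb}_{\varepsilon_s}(\Lambda)}$;
- a neighbourhood $V_s$ and a tower $T_s$ at $y_s$, as in (T1), with $\overline{T_s}\subset\mathrm{Nb}_{2\varepsilon_s}(\Lambda)\setminus\Lambda$.

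Suitable pieces of the $\gamma_n$ give $f$-orbit segments $\Sigma_s$ from $V_s$ to $V_{s+1}$, with $\Sigma_0\subset\mathrm{Nb}_{\varepsilon/2}(K)$ and $\Sigma_s\subset W_s$ for $s\ge1$. Let $x'$ be the initial point of $\Sigma_0$, and put $g_0=f$, $\Gamma_0=\Sigma_0$. Applying (T1) successively in the towers $T_s$, we get maps $g_s$ and $g_s$-orbit segments
$$\Gamma_s\subset\Gamma_{s-1}\cup\Sigma_s\cup T_s$$
from $x'$ to $V_{s+1}$. The $g_s$ converge in $C^1$ to a diffeomorphism $g$ close to $f$ and equal to $f$ on $\Lambda$.

The lengths of the $\Gamma_s$ tend to infinity, since their endpoints tend to $\Lambda$ and $x'\notin\Lambda$. So the forward $g$-orbit of $x'$ lies in $\overline{\bigcup_s\Gamma_s}$. This set lies in $\mathrm{Nb}_\varepsilon(K)$ and has only finitely many points outside each neighbourhood of $\Lambda$.

If $x'$ were $g$-periodic, its orbit would miss $T_s$ for large $s$. It would then be a $g_s$-orbit and contain $\Gamma_s$, which ends in $T_{s+1}$, a contradiction. Hence $\omega_g(x')\subset\Lambda$, and equality follows from minimality. ∎

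The core of the paper is the following statement, proved in §§4–5.

**Proposition 3.** *Suppose that $x\notin\Lambda=\omega(x)$, where $\Lambda$ is an infinite minimal set with property* (P). *For all $\mathcal U$ and $\varepsilon$, there are $g\in\mathcal U$ and $x'\in B(x,\varepsilon)$ such that the forward $g$-orbit of $x'$ stays within $\varepsilon$ of the set $\{f^l(x):l\ge0\}$ and converges to a hyperbolic periodic orbit in $\mathrm{Nb}_\varepsilon(\Lambda)$.*

*Proof of Theorem A′.* It suffices to obtain the conclusion for points $x'$ arbitrarily close to $x$. We can then conjugate by a diffeomorphism $C^1$-close to the identity that sends $x'$ to $x$.

Suppose first that $x\in\Lambda$. If $\Lambda$ is periodic, there is nothing to prove. Otherwise, apply (T1) at $f(x)$ with $p=q=x$, and perturb the derivative along the resulting periodic orbit to make it hyperbolic.

Now let $x\notin\Lambda$. If $\Lambda$ is a hyperbolic periodic orbit, an entry point $y$ of a small neighbourhood lies in $W^s(\Lambda)\setminus\Lambda$. Apply (T1) at $y$, with $p$ the initial point of some $\gamma_n$ and $q=f^{N+1}(y)$. A small tower misses the closure of the forward orbit of $q$, so we are done.

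If $\Lambda$ is infinite, Lemma 2 lets us assume that $\omega(x)=\Lambda$. In case (P), apply Proposition 3.

In case (H), let $O$ be the orbit of $q_n$ for a fixed large $n$. Each $q_{n'}$ with $n'$ large is a limit of points of $W^s(O)$ whose forward orbits stay near $\Lambda$. Hence so is $b=\lim q_{n'}\in\omega(x)$. Apply (T1) at $b$, with a tower whose closure misses $x$ and $O$. Take $p=x$, and take $q$ on one of these forward orbits, after its last visit to the tower. ∎

Corollary B is a consequence of the following statement, applied with $\Lambda\subset\omega(x)$ and $K=M$, and of its analogue for $f^{-1}$.

**Corollary B′.** *For generic $f$, if $x\rightsquigarrow_K\Lambda$ and $\varepsilon>0$, then some point of $B(x,\varepsilon)$ has a forward $f$-orbit that stays in $\mathrm{Nb}_\varepsilon(K)$ and converges to a hyperbolic periodic orbit in $\mathrm{Nb}_\varepsilon(\Lambda)$.*

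*Proof.* Let $V$ and $W\subset W'$ be finite unions of elements of a countable basis of $M$. Consider the diffeomorphisms having a forward orbit that starts in $V$, stays in $W'$, and converges to a hyperbolic periodic orbit in $W$. They form an open set. A generic $f$ is Kupka–Smale and lies on the boundary of none of these countably many open sets. Now apply Theorem A′. ∎

## 4. Three linear lemmas

The first lemma is a version of the linear algebra behind Pugh's closing lemma [P].

**Lemma 4.** *Let $|\cdot|_k$, $k\ge0$, be Euclidean norms on a finite-dimensional space $V$, and let $\eta>0$. There are a Euclidean norm $\|\cdot\|$ and linear maps $\Pi_0=0,\Pi_1,\dots,\Pi_N=I$ such that, with $\mu_k=\min_{\|u\|=1}|u|_k$,*
$$|(\Pi_{k+1}-\Pi_k)v|_k\le\eta\mu_k\|v\|,\qquad \|\Pi_k-\tfrac12I\|\le\tfrac12+\eta. \tag{1}$$

*Proof.* We use induction on $\dim V$; dimension zero is trivial. Let $u_k$ minimize $|\cdot|_k$ on the unit sphere of $|\cdot|_0$, and let $u$ be a limit point of $(u_k)$. Choose a functional $\xi$ with $\xi(u)=1$. Put $V'=\ker\xi$, and let $\pi$ be the projection onto $V'$ along $u$.

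Give $V'$ the norms $|v|'_k=\min_t|v+tu|_k$. There are linear maps $S_k:V'\to V$ with $\pi S_k=I$ and $|S_kv|_k=|v|_k'$. The induction hypothesis, with $\eta/4$, gives $\|\cdot\|'$, $N'$, $\Pi_k'$ and $\mu'_k$. Set
$$\|v\|^2=\|\pi v\|'^{\,2}+\tau^2\xi(v)^2,\qquad P_k=\sum_{l<k}S_l(\Pi'_{l+1}-\Pi'_l)\pi\quad(k\le N').$$
As $\tau\to0$, we have $\|P_k-\Pi'_k\pi\|\to0$ for $k\le N'$, and $\mu_k\to\mu'_k$ for $k<N'$. Fix a small $\tau>0$. The first inequality of (1) then holds for these $P_k$, with $\eta/2$.

By equivalence of norms, $|u_k|_k\le C_1\mu_k$ for all $k$, with $C_1$ independent of $k$. Take $n\geq 2C_1/(\tau\eta)$, and choose $n$ times $k\ge N'$ at which $u_k$ is very close to $u$. Put $P_{k+1}-P_k=\xi(\cdot)u_k/n$ at those times, and $P_{k+1}=P_k$ at the others. Let $N$ exceed the last chosen time. The first inequality still holds with $\eta/2$.

Each $P_k$ is as close as we wish to $\Pi_k'\pi$, or to $\pi+t(I-\pi)$ for some $t\in[0,1]$. Moreover $P_N$ is as close as we wish to $I$. Thus $\Pi_k=P_kP_N^{-1}$ satisfies (1). ∎

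From now until the end of §5, $\Lambda$ is an infinite minimal set with property (P). By [G], there are a continuous Riemannian metric and $\lambda<1$ such that, on $\Lambda$, the three bundles are orthogonal and
$$\|Df|E^s\|<\min\{\lambda,\ m(Df|E^c)\},\qquad m(Df|E^u)>\max\{\lambda^{-1},\ \|Df|E^c\|\}. \tag{2}$$
Extend the orthogonal splitting continuously to a neighbourhood of $\Lambda$. Fix $\Theta>\max\|Df^{\pm1}\|$, and let $0<\rho<1/\Theta$.

The second lemma is a control-theoretic relative of Selgrade's theorem [S].

**Lemma 5.** *There is $T_0$ with the following property. Given $T\geq T_0$, $y\in\Lambda$, a line in $E^c(y)$ and a line in $E^c(f^Ty)$, one can perturb each map $A_k=Df|E^c(f^ky)$, $0\le k<T$, by at most $\rho$ so that the product sends the first line to the second.*

*Proof.* Write $V_k=E^c(f^ky)$. Let $\mathcal R_k\subset V_k$ be the union of the lines reachable at time $k$. Then $A_k\mathcal R_k\subset\mathcal R_{k+1}$. More precisely, $A_ku+e\in\mathcal R_{k+1}$ whenever $u\in\mathcal R_k$ and $|e|\le\rho|u|$. With $\beta=\rho/(\Theta+\rho)$, this gives
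$$A_ku\notin\mathcal R_{k+1},\quad |u'-u|\le\beta|u|\quad\Longrightarrow\quad u'\notin\mathcal R_k. \tag{3}$$

Suppose that there are examples with $\mathcal R_T\ne V_T$ and $T$ arbitrarily large. The largest dimension of a subspace contained in $\mathcal R_k$ is nondecreasing in $k$. So it is constant, positive and less than $\dim E^c$ on arbitrarily long intervals. Relabel such an interval as $[0,n]$. Choose a subspace $P_0\subset\mathcal R_0$ of this dimension, and put $P_{k+1}=A_kP_k$.

Write $\bar u$ for the class of $u$ in $V_k/P_k$. For $k\ge1$, the set $\mathcal R_k$ contains the closed ball of radius $\rho|v|/\Theta$ about each $v\in P_k$. Hence
$$u\notin\mathcal R_k\quad\Longrightarrow\quad|u|\le|\bar u|/\beta. \tag{4}$$

Fix $l\le n$, a nonzero $v_l\in P_l$, and a nonzero class in $V_l/P_l$. By maximality of the dimension, this class has a representative $u_l\notin\mathcal R_l$. Let $u_k,v_k$ be the pullbacks of $u_l,v_l$, and put
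$$a_k=|\bar u_k|/|v_k|,\qquad s_k=\sup\{t:u_k+tv_k\notin\mathcal R_k\}\ge0 .$$
For $1\le k<l$, (4) gives $s_k\le2a_k/\beta$, and (3) gives $s_k\ge s_{k+1}+\beta a_k$. Therefore $s_{k+1}\le(1-\beta^2/2)s_k$, and
$$a_{l-1}\le2\beta^{-2}(1-\beta^2/2)^{l-1-k}a_k .$$
The class and the vector $v_l$ were arbitrary. So the action on $P_k$ dominates the action on $V_k/P_k$, with uniform constants.

Take a limit at the midpoints of longer and longer intervals. We obtain a full orbit in $\Lambda$ carrying a proper nonzero invariant subbundle of $E^c$ that dominates the quotient. The graph transform gives it an invariant complement, with angle bounded below, and hence a dominated splitting along this orbit. The splitting extends to the closure of the orbit, which is $\Lambda$. This contradicts (P). ∎

**Lemma 6.** *There are $C\ge1$ and $\theta<1$ with the following property. Consider a sequence, indexed by $n$, of periodic pseudo-orbits $(b_t)_{t\in\mathbb Z/p}$ and nonzero vectors $w\in T_{b_0}M$. Suppose that $b_0\to y\in\Lambda$, and that the following tend to zero: $\max_t d(b_t,\Lambda)$, $\max_t d(f(b_t),b_{t+1})$, and the angle between $w$ and $E^s\oplus E^c$.*

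*Then for large $n$ there is a $p$-periodic sequence of linear maps $L_t:T_{b_t}M\to T_{b_{t+1}}M$, $\rho$-close to $Df(b_t)$, with hyperbolic product over the period, such that $w_t=L_{t-1}\cdots L_0w$ satisfies:*

(a) *$|w_t|\le C\theta^t|w|$ for all $t\ge0$;*

(b) *for each fixed $t$, $|w_t|\le C\,m(Df^t|E^c(y))\,|w|$ when $n$ is large.*

*Proof.* We have $p\to\infty$, since $\Lambda$ has no periodic point. Rotate the splitting at $b_0$ by $o(1)$ so that $w=w^s+w^c$. Choose maps $A_t:T_{b_t}M\to T_{b_{t+1}}M$ that preserve the splitting and are $o(1)$-close to $Df(b_t)$. Their strings of any fixed length are uniformly $o(1)$-close to strings of $Df$ over $\Lambda$. So Lemma 5, applied with $\rho/4$, gives $T_0$ such that lines in $E^c$ can be steered arbitrarily in $T_0$ steps by $\rho/2$-perturbations of the $A_t$.

Put $L_t=A_t$ on $E^s\oplus E^u$. By (2), the stable component of $w_t$ satisfies (a) and (b). If $w^c=0$, put $L_t=A_t$ on $E^c$ too. Otherwise, fix $J\ge T_0$ with
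$$(2\Theta^2)^{T_0}\big(1-\rho/(2\Theta)\big)^{J-T_0}\le1/4 .$$
Cut the period into blocks of length $J$, followed by a last block of length in $[J,2J)$.

In each block but the last, use the first $T_0$ steps to steer the centre component into the most contracted direction of the product of the remaining maps. Multiply each remaining map by $1-\rho/(2\Theta)$ on $E^c$. If $A$ is the unperturbed product over the block, the length of the centre component is multiplied by at most $\frac14m(A|E^c)$. Supermultiplicativity of $m$ gives (b), with a constant depending only on $J$ and $\Theta$. In the last block, steer the centre component into the line of $w^c$.

By (P) and supermultiplicativity, $\int\log m(Df^J|E^c)\,d\nu\le0$ for every $f^J$-invariant probability $\nu$ on $\Lambda$. Hence, for some $q$, every product of $q$ consecutive block values $m(Df^J|E^c)$ over $\Lambda$ is less than $2^q$. The same holds along our pseudo-orbits for large $n$. So
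$$|w^c_t|\le C'2^{-t/J}|w^c|\qquad(0\le t\le p),$$
with $C'$ depending only on $J,q,\Theta$. Since $w_p^c$ is a multiple of $w^c$ and $p\to\infty$, (a) follows with $\theta=\max\{\lambda,2^{-1/(2J)}\}$.

Finally, multiply $L_0$ by a scalar slightly less than $1$ to make the product hyperbolic. ∎

## 5. Proof of Proposition 3

### 5.1. Constants

The order of the choices matters. Take $\rho$ from (T4), then $C,\theta$ from Lemma 6, and put
$$\kappa=\min\Big\{\frac1{80C},\frac{\rho}{16\Theta}\Big\},\qquad\eta=\frac{\rho\kappa}{4\Theta}.$$

For $y\in\Lambda$, apply Lemma 4 to $E^c(y)$ with $|v|_k=|Df^kv|$. Data that work with $\eta/2$ at $y$ work with $\eta$ at nearby points. We may also rescale the norm, and prolong the sequence by $\Pi_k=I$. By compactness there are $N\geq 1$ and $R$, independent of $y$, and norms $\|\cdot\|_y$ satisfying (1) with
$$|v|\le\|v\|_y\le R|v|\qquad(v\in E^c(y)).$$

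Choose $H$ with $C\theta^H\Theta^NR\le1/20$, and put $\delta=\Theta^{-2(N+H)}$. Let $d_\delta\le d$ be the distance of a continuous Riemannian metric given near $\Lambda$ by
$$|v|_\delta^2=\delta^2|v^s|^2+|v^c|^2+|v^u|^2 .$$

### 5.2. A closest return

Write $x_l=f^l(x)$. These points are distinct, and each is isolated in the closure of the forward orbit. Let $r_0=r_0(n)$ be the least $d_\delta$-distance between two of $x_0,\dots,x_n$. Then $r_0\to0$, and both indices of a minimizing pair tend to infinity. Pass to a subsequence along which this pair converges to some $y\in\Lambda$. All symbols $o(\cdot)$ and $O(\cdot)$ refer to $n\to\infty$, and all assertions are for large $n$.

Put $y_k=f^k(y)$ and $A^k=Df^k(y)$. The points $y_k$, $k\in\mathbb Z$, are distinct. For bounded $k$, identify a neighbourhood of $y_k$ with a neighbourhood of $0$ in $T_{y_k}M$. On $T_yM$ use the Euclidean norm
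$$\|v\|^2=\delta^2|v^s|^2+\|v^c\|_y^2+|v^u|^2 ,$$
which satisfies $|v|_\delta\le\|v\|\le R|v|_\delta$. Let $\mu_k=\min\{|A^kv|:v\in E^c(y),\ \|v\|=1\}$. Then $0<\mu_k\le m(A^k|E^c)\le\Theta^k$, and
$$\mu_{k+t}\ge m(Df^t|E^c(y_k))\,\mu_k. \tag{5}$$
Orthogonality, (2) and the choice of $\delta$ give
$$|A^kv|\ge\mu_k\|v\|\qquad\text{for all }v\in T_yM,\quad0\le k\le N+H. \tag{6}$$

Start with the minimizing pair, whose $\|\cdot\|$-distance is at most $2Rr_0$. If a third point $x_l$, $l\le n$, is closer to one of its points than $0.99$ times this distance, pass to that closer pair, and repeat. All these distances are at least $r_0/2$, so the process stops after boundedly many steps.

We obtain $i<j\le n$. Put $v=x_j-x_i$ and $r=\|v\|$. Then $r_0/2\le r\le2Rr_0$, and every other $x_l$, $l\le n$, in the chart is at $\|\cdot\|$-distance at least $0.99r$ from both $x_i$ and $x_j$. By the parallelogram law,
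$$\|x_l-x_i-v/2\|\ge\sqrt{0.99^2-1/4}\;r>0.854\,r. \tag{7}$$
Both $i$ and $p=j-i$ tend to infinity.

### 5.3. Removing the unstable component

We claim that there is an $f$-orbit $x'_l=f^l(x')$ such that
$$d(x'_l,x_l)=O(\lambda^{j-l}r)\qquad(0\le l\le j), \tag{8}$$
and such that $v'=x_j'-x_i'$ satisfies
$$v'\in E^s(y)\oplus E^c(y),\qquad v'=v^s+v^c+o(r). \tag{9}$$

If $E^u=0$, take $x'=x$. Otherwise, take a small disc of dimension $\dim E^u$, tangent to a narrow unstable cone, through $x_{l_0}$ for a fixed large $l_0$. The graph transform gives discs of fixed radius through all $x_l$, $l\ge l_0$. The map $f^{-1}$ sends each into the preceding one and contracts it by $\lambda$. Within distance $O(r)$ of $x_j$, the tangent spaces of the $j$-th disc tend to $E^u(y)$. So this part of the disc is a graph
$$q(u)=x_j+u+o(r),\qquad u\in E^u(y),\quad|u|\le2r .$$
Since $f^{-p}(q(u))=x_i+o(r)$, the $E^u(y)$-component of $q(u)-f^{-p}(q(u))$ is $v^u+u+o(r)$. As $|v^u|\le r$, Brouwer's theorem gives a zero $u$. Take $x'_j=q(u)$. This proves the claim.

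The points $x'_0,\dots,x'_j$ are distinct. Otherwise $x'_t=x'_0$ for some $0<t\le j$, which contradicts (8) and the isolation of $x$.

We prove separation estimates by contradiction along subsequences. An index $l=l(n)<j$ may then be assumed to be either *early*, meaning $j-l\to\infty$, or *late*, meaning that $j-l$ is constant. For an early index, $d(x_l',x_l)=o(r)$. In particular,
$$\text{two distinct early points are at distance at least }r_0/2. \tag{10}$$
A late point converges to $y_{l-j}$, and so stays away from each fixed $y_k$ with $k\ge0$.

### 5.4. Pugh's path and the stopping time

For $0\le k\le N$, put
$$\zeta_k=v'-\Pi_kv'^{\,c},\qquad z_k=x'_{i+k}+A^k\zeta_k .$$
Thus $z_0=x'_j$ and $z_k\to y_k$. By (1) and the continuity of $Df$,
$$d(f(z_k),z_{k+1})\le\Theta\eta\mu_kr+o(r)\le\rho\kappa\mu_kr/3. \tag{11}$$

We have the following separation property.

**(S)** *Let $0\le k\le N+H$, $l<j$ and $l\ne i+k$. Then $x'_l$ is at distance at least $\mu_kr/4$ from $x'_{i+k}$, and also from $z_k$ if $k\le N$.*

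To prove it, we may assume that $x'_l-x'_{i+k}=O(r)$. Then $l\to\infty$, and $\zeta=x'_{l-k}-x'_i$ is $O(r)$. The index $l-k$ is early and differs from $i$. So (7) gives $\|\zeta-v/2\|\ge0.85r$.

On the other hand, (1), (9) and orthogonality give $\|\zeta_k-v/2\|\le0.52r$. The same bound holds with $0$ in place of $\zeta_k$. Hence $\|\zeta\|$ and $\|\zeta-\zeta_k\|$ are at least $0.33r$. Since $x'_l-x'_{i+k}=A^k\zeta+o(r)$, (S) follows from (6).

Let $k_0$ be the first $k<N$ such that
$$|A^k\zeta_k|\le\kappa\mu_kr ,$$
and let $k_0=N$ if there is none. Together with (S), this definition gives
$$d(z_k,x'_l)\ge\kappa\mu_kr/2\qquad(k<k_0,\ l<j). \tag{12}$$

### 5.5. The case $k_0<N$

Consider the periodic pseudo-orbit
$$(b_0,\dots,b_{p-1})=(z_{k_0},\ x'_{i+k_0+1},\dots,x'_{j-1},\ z_0,\dots,z_{k_0-1}).$$
Put $a=x'_{i+k_0}$ and $w=\exp_{b_0}^{-1}(a)$. Then $w\ne0$. This is clear if $k_0=0$. If $k_0>0$, it follows from (1), which gives $|A^{k_0-1}\zeta_{k_0}|\ge(\kappa-2\eta)\mu_{k_0-1}r>0$.

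By (9), the angle between $w$ and $E^s\oplus E^c$ tends to zero. Also
$$|w|\le2\kappa\mu_{k_0}r\le\Theta^NRr_0 . \tag{13}$$
Lemma 6, with $b_0\to y_{k_0}$, provides maps $L_t$ and vectors $w_t$.

Let $Y=\{x'_0,\dots,x'_{j-1},z_0,\dots,z_{k_0}\}$. For $t\in\mathbb Z/p$, define
$$\sigma_0=\min\{\sqrt r,\ d(b_0,Y\setminus\{a,b_0\})\},\qquad\sigma_t=\min\{\sqrt r,\ d(b_t,Y\setminus\{b_t\})\}\quad(t\ne0).$$
Since the $y_k$ are distinct, (S) gives
$$\sigma_t\ge\mu_{k_0+t}\,r/4\qquad(0\le t\le H). \tag{14}$$

Every jump satisfies $d(f(b_t),b_{t+1})\le\rho\sigma_t$. At $z_k$ with $k<k_0$, this follows from (11) and (12). At $b_0$ we have $b_1=f(a)$, so the jump is at most $2\Theta|w|\le\rho\sigma_0$. There are no other jumps.

**Claim 1.** *There is $c>0$, independent of $n$, such that $\sigma_t\ge c|w|$ for all $t$.*

Otherwise, along a subsequence, two distinct points of $Y$ are at distance $o(|w|)$. By (10) and (13), they are not both early. Distinct points that are late or among the $z_k$ converge to distinct points of the orbit of $y$. So exactly one of the two points is early.

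If the other is late, apply a bounded iterate of $f$ to turn it into $z_0$. In all cases we get $d(z_k,x'_l)=o(|w|)$ for some $k\le k_0$ and $l<j$. For $k<k_0$ this contradicts (12). For $k=k_0$ it contradicts (S) or the definition of $w$. This proves Claim 1.

**Claim 2.** *$|w_t|\le\sigma_t/10$ for all $t\ge0$, with $\sigma_t$ extended periodically.*

For $t\le H$, Lemma 6(b), (13), (5) and (14) give
$$|w_t|\le2C\kappa\,\mu_{k_0+t}\,r\le\sigma_t/10 .$$
Fix $H'>H$ with $C\theta^{H'}\le c/10$. For $t\ge H'$, use Lemma 6(a) and Claim 1.

There remain the finitely many $t$ with $H<t<H'$. Here $b_t$ is early and tends to $y_{k_0+t}$. So it stays away from late points and from $z_0,\dots,z_{k_0}$. By (10), $\sigma_t\ge r_0/2$. On the other hand,
$$|w_t|\le C\theta^H\Theta^NRr_0\le r_0/20 .$$
This proves Claim 2.

The balls $B(b_t,\sigma_t/3)$ are disjoint and contain none of $x'_0,\dots,x'_{i+k_0-1}$. Apply (T4) with
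$$G_t=\exp_{b_{t+1}}\circ L_t\circ\exp_{b_t}^{-1}.$$
For the resulting $g\in\mathcal U$, the points $b_t$ form a hyperbolic periodic orbit $O$, and $g^{i+k_0}(x')=a$. By Claim 2, $g^t(a)=\exp_{b_t}(w_t)$ for all $t\ge0$. Since $w_t\to0$, we have $x'\in W^s(O)$.

### 5.6. The case $k_0=N$

Here $E^s\ne0$, since otherwise (1) would force a stop by time $N-1$. We have
$$z_N-x'_{i+N}=A^Nv'^{\,s}\in E^s(y_N),$$
and this vector is $O(r)$.

Take a flat disc $\Delta_j$ of small fixed radius through $x'_j$, parallel to $E^s(y)$. The backward graph transform gives discs $\Delta_l\ni x'_l$, for $i+N\le l\le j$, of fixed radius and tangent to a narrow stable cone. The map $f$ sends $\Delta_l$ into $\Delta_{l+1}$ and contracts it by $\lambda$.

Let $\Delta\subset\Delta_{i+N}$ be the closed disc about $x'_{i+N}$ of radius $|z_N-x'_{i+N}|+r$. Near $x'_{i+N}$, the disc $\Delta_{i+N}$ is a graph over $E^s(y_N)$ with slope $o(1)$. So, on any $O(r)$-neighbourhood of $z_N$, there is a shear $h$ with
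$$h(z_N)=z_N+o(r),\qquad Dh=I+o(1),$$
that maps the disc of radius $r/2$ about $z_N$ in $z_N+E^s(y_N)$ into $\Delta$.

Apply (T4) at $z_0,\dots,z_{N-1}$, with $\sigma_k=\kappa\mu_kr/2$ and
$$G_k(z_k+u)=z_{k+1}+Df(y_k)u ,$$
except that $G_{N-1}$ is followed by $h$. This is allowed by (11). By (12), the resulting $g\in\mathcal U$ satisfies $g^{i+N}(x')=x'_{i+N}\in\Delta$.

The discs $f^t(\Delta)$, $0\le t<p-N$, miss the balls $B(z_k,\sigma_k/3)$. Indeed, for fixed $t$ they converge to $y_{N+t}$. For $t\to\infty$ they have diameter $o(r)$ and contain a point $x'_l$ with $l<j$, so (12) applies.

The next disc, $f^{p-N}(\Delta)$, lies in the flat disc $\Delta_j$, contains $z_0$, and has diameter $o(r)$. The maps $G_k$ carry it back into $\Delta$. Thus $g^p$ is a contraction of $\Delta$ into itself, and the orbit of $x'$ converges to a periodic orbit $O$.

To make $O$ hyperbolic, multiply $Df(y_{N-1})|E^c\oplus E^u$ in the definition of $G_{N-1}$ by a suitable scalar close to $1$. This changes nothing on the discs. It multiplies the eigenvalues of the return map transverse to $\Delta$ by that scalar.

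In both cases, $x'\to x$ and $O$ lies within $o(1)$ of $\Lambda$. The forward $g$-orbit of $x'$ lies within $o(1)$ of $\{x_l:l\ge0\}$. Taking $n$ large proves Proposition 3, and with it Theorems A′ and A and Corollaries B′ and B. ∎

## 6. Proof of Theorem C

For $\mathcal W$ in a countable basis of $\mathcal K(M)$ and $n\ge1$, consider the following sets of diffeomorphisms $g$.

- $\mathcal S(\mathcal W)$: some forward orbit converges to a hyperbolic periodic orbit and has closure in $\mathcal W$.
- $\mathcal T(\mathcal W)$: some orbit with closure in $\mathcal W$ is a transverse intersection of $W^u(P)$ and $W^s(Q)$, for hyperbolic periodic orbits $P,Q$. A hyperbolic periodic orbit itself is allowed.
- $\mathcal F(\mathcal W,n)$: some $z$ satisfies $\{g^k(z):|k|\le l\}\in\overline{\mathcal W}$ for every $l\ge n$.

The first two kinds of set are open and the third is closed. Let $f$ lie on none of their boundaries, be Kupka–Smale, satisfy (T3), and satisfy Corollary B′ in both time directions. These are generic conditions.

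**Proposition 7.** *Let $K\in\mathrm{pOrb}(f)\cap\mathcal W$. Every neighbourhood $\mathcal U$ of $f$ contains some $g$ with hyperbolic periodic orbits $P,Q$ and an orbit in $W^u(P)\cap W^s(Q)$ whose closure belongs to $\mathcal W$.*

*Proof.* The set $K$ is invariant. If it is minimal, Corollary B′ gives periodic orbits converging to $K$. So assume it is not minimal.

Call $z\in K$ *good* if it is not periodic and $z\rightsquigarrow_K\Lambda_z$ for some minimal set $\Lambda_z\subset K\setminus\{z\}$.

*Step 1: good points are dense in $K$.* A point lying in no minimal set is good: take $\Lambda_z\subset\omega(z)$. If $z\in\Lambda$ and $z'\in\Lambda'$ lie in different minimal sets, (T3) gives $z\rightsquigarrow_K\Lambda'$ or $z'\rightsquigarrow_K\Lambda$. So the points that are not good lie in countably many periodic orbits and at most one further minimal set.

Each minimal subset is nowhere dense in $K$. Otherwise it would be an invariant, open and closed proper subset of $K$, contradicting (T3). Baire's theorem now gives the density. It also follows that $K$ is infinite.

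*Step 2: $f\in\mathcal S(\mathcal W)$.* Take $N$ from (T1) for $\mathcal U$. Choose a finite set $Z$ of good points such that every compact set between $Z$ and $K$ belongs to $\mathcal W$. For small $\tau>0$ and $z\in Z$, put
$$Y_z=\mathrm{Nb}_\tau(\{z,\dots,f^N(z)\}).$$
Then $\overline{Y_z}\cap\Lambda_z=\emptyset$. By enlarging $Z$, we may assume that two of the $Y_z$ are disjoint. Choose $V_z$ and a tower with closure in $Y_z$, as in (T1).

By (T3), some orbit segment $\gamma\subset\mathrm{Nb}_\tau(K)$ meets every $V_z$. Choose $z$ for which the first visit of $\gamma$ to $Y_z$ is latest. Then the initial point $p$ of $\gamma$ is not in $Y_z$. By Corollary B′, some forward orbit starts in $V_z$, stays in $\mathrm{Nb}_\tau(K)$, and converges to a hyperbolic periodic orbit $Q$ disjoint from $\overline{Y_z}$. Let $q$ be a point on it after its last visit to $Y_z$.

Connect $p$ to $q$ by (T1), obtaining $g\in\mathcal U$. The forward $g$-orbit of $p$ follows $\gamma$ until it enters $Y_z$, so it meets every $Y_{z'}$, $z'\in Z$. It stays in $\mathrm{Nb}_\tau(K)$ and converges to $Q$.

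As $\tau\to0$, we have $g\to f$ uniformly. So the closures of the forward $g$-orbits of $g^{-N}(p)$ accumulate only on sets between $Z$ and $K$. Hence $g\in\mathcal S(\mathcal W)$ for small $\tau$. Since $\mathcal U$ is arbitrary and $f\notin\partial\mathcal S(\mathcal W)$, we get $f\in\mathcal S(\mathcal W)$. This holds for every basis element containing $K$.

*Step 3: the backward end.* Choose $Z$, $Y_z$, $V_z$ and towers as before, now using points that are good for $f^{-1}$. By Step 2, some forward $f$-orbit $\gamma$, with closure in $\mathrm{Nb}_\tau(K)$, meets every $V_z$ and converges to a hyperbolic periodic orbit $Q$.

If $\gamma$ visits every $Y_z$ infinitely often, then $Q$ meets every $\overline{Y_z}$. In that case take $g=f$ and the orbit $Q$.

Otherwise, choose $z$ for which the last visit of $\gamma$ to $Y_z$ is earliest, and let $q$ be the next point of $\gamma$. Note that $Q\cap Y_z=\emptyset$. By Corollary B′ for $f^{-1}$, some backward orbit starts in $V_z$, stays in $\mathrm{Nb}_\tau(K)$, and converges to a hyperbolic periodic orbit $P$ disjoint from $\overline{Y_z}$. Choose $p$ on it whose backward orbit misses $Y_z$. Connect $p$ to $q$ by (T1). The resulting orbit lies in $W^u(P)\cap W^s(Q)$ and in $\mathrm{Nb}_\tau(K)$. It meets $Y_{z'}\cup f(Y_{z'})$ for every $z'\in Z$.

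In either case, as $\tau\to0$, the orbit closures accumulate only on invariant sets between $Z$ and $K$. So they belong to $\mathcal W$ for small $\tau$. ∎

*Proof of Theorem C(1).* If $f$ is tolerance stable, Proposition 7 gives $\mathrm{pOrb}(f)\subset\mathrm{Orb}(f)$. So $f$ has OSP.

Conversely, suppose that $f$ has OSP. If $g_n\to f$, every limit of elements of $\mathrm{Orb}(g_n)$ lies in $\mathrm{pOrb}(f)=\mathrm{Orb}(f)$. This is upper semicontinuity. If $f$ has an orbit with closure in $\mathcal W$, then $f$ belongs to some $\mathcal F(\mathcal W,n)$, hence to its interior. So every nearby $g$ has an orbit with closure in $\overline{\mathcal W}$. This is lower semicontinuity. ∎

*Proof of Theorem C(2).* Let $K\in\mathrm{pOrb}(f)\cap\mathcal W$, and let $\mathcal U$ contain no diffeomorphism with a deficient connection. The orbit given by Proposition 7 then has $\dim W^u(P)+\dim W^s(Q)\ge\dim M$.

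If this orbit is not periodic, each of its points is isolated in its closure. A small change of the derivative at one of them makes the intersection transverse and preserves the orbit. Thus $f\in\overline{\mathcal T(\mathcal W)}$, and so $f\in\mathcal T(\mathcal W)$. As $\mathcal W\ni K$ is arbitrary, $K\in\mathrm{Orb}(f)$. ∎

## 7. Proof of Theorem D

Let $d=\dim M\ge3$. Take a smooth orientation-preserving Plykin embedding $\varphi:\mathbb D^2\to\operatorname{int}\mathbb D^2$. It has a compact trapping region $X$, the disc minus three open discs, whose maximal invariant set is a transitive hyperbolic attractor of unstable dimension one. On $\Omega=\mathbb D^2\times\mathbb D^{d-3}\times[-1,1]$, put
$$\Phi(u,v,t)=(\varphi(u),v/2,3t).$$
The maximal invariant set in $C_0=X\times\mathbb D^{d-3}\times[-1,1]$ is a basic set of unstable dimension two. Fix a periodic orbit $P_0$ in it.

**The construction.** In one chart of $M$, place three models far from each other: $\Phi|\Omega$, and two orientation-preserving linear saddles on closed balls $C_{-2}$ and $C_2$. The fixed points $P\in C_{-2}$ and $Q\in C_2$ have unstable dimensions one and two respectively. Call this partial map $f_0$, and add two orientation-preserving transitions.

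- Take a small closed ball $C_{-1}\subset f_0(C_{-2})\setminus C_{-2}$ centred on $W^u(P)$. Map it into $\operatorname{int}C_0\setminus\Phi(\Omega)$, so that the image of its arc of $W^u(P)$ crosses $\{t=0\}$ transversally.
- Take a small closed ball $C_1\subset\Phi(C_0)\setminus\Omega$ centred on $W^u(P_0)$. Map it into $\operatorname{int}C_2\setminus f_0(C_2)$, so that $W^u(P_0)$ meets $W^s(Q)$ transversally.

The map is now defined on five disjoint balls with disjoint images. By the disc theorem it extends to a smooth diffeomorphism $f_0$ of $M$. Put $C=\bigcup_{k=-2}^2C_k$.

There are no transitions from $C_k$ to $C_l$ with $l<k$. Hence there are $\varepsilon>0$ and a $C^1$-neighbourhood $\mathcal V$ of $f_0$ with the following property, where $P,Q$ denote the continuations.

**(∗)** *For $g\in\mathcal V$, an orbit in $\mathrm{Nb}_\varepsilon(C)$ that meets both $\mathrm{Nb}_\varepsilon(C_{-2})$ and $\mathrm{Nb}_\varepsilon(C_2)$ lies in $W^u(P)\cap W^s(Q)$.*

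Since $1+(d-2)<d$, a Kupka–Smale map in $\mathcal V$ has no such orbit.

**Connections are dense.** We claim that, if $\mathcal V$ is small, the maps having an orbit in $C$ from $P$ to $Q$ are $C^r$-dense in $\mathcal V\cap\mathrm{Diff}^r(M)$.

Let $g\in\mathcal V\cap\mathrm{Diff}^r(M)$, and consider the arc of $W^u(P)$ in $g(C_{-1})$ that crosses $\{t=0\}$. An orbit can leave $C_0$ only with $t>1$ or with $t<-1$. These two possibilities define disjoint nonempty open subsets of the arc. So some interior point $z$ of the arc stays in $C_0$ forever, and it lies in the stable set of the continued basic set.

The stable manifold of $P_0$ is dense in this stable set. More precisely, $z$ is a limit of points of $W^s(P_0)$ whose forward orbits stay in $C_0$. By the inclination lemma, $z$ is therefore a limit of points $z'\in W^s(Q)$ whose forward orbits stay in $C_0\cup C_1\cup C_2$.

Compose $g$ with a $C^r$-small diffeomorphism, supported in $g(C_{-1})$, that sends $z$ to such a point $z'$. This changes $g$ only on $C_{-1}$ and creates the required orbit. The claim follows.

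**Conclusion.** Every $f\in\mathcal V\cap\mathrm{Diff}^r(M)$ is a $C^r$-limit both of maps $g_1$ with such an orbit and of Kupka–Smale maps $g_2$. By (∗), the sets $\mathrm{Orb}(g_1)$ and $\mathrm{Orb}(g_2)$ are at distance at least $\varepsilon$. So $f$ is not tolerance stable.

If $f$ itself is Kupka–Smale, the connecting orbits of the maps $g_1$ are arbitrarily fine pseudo-orbits of $f$. By (∗), no orbit of $f$ is $\varepsilon$-close to them. So $f$ does not have OSP. ∎
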